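# Whitney extension and analytic discs: linear and nonlinear function spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the closed subsets $C$ of a manifold $M$ whose smooth Whitney jets can be extended by a continuous linear operator. The criterion is geometric: points near $C$ must be centres of small analytic discs whose boundaries lie, for the most part, much nearer to $C$. On the real line this is equivalent to the divergence of a Wiener-type integral. These results answer a question posed by Mityagin in 1961. The same condition is necessary and sufficient for the restriction of manifold-valued maps to $C$ to be a submersion, and the restriction map is then a locally trivial fibre bundle.

## 1. Introduction

Whitney [Wh] described the families of derivatives that a smooth function on $\mathbb R^d$ can have along a closed set, now called Whitney jets. Whether an extension can be chosen to depend linearly and continuously on the jet depends on the set. This is possible for a half-space, but not for a point or an exponentially thin cusp [Mit, Se, Ti]. Mityagin [Mit, p. 124] asked for a geometric characterisation of the compact sets that have such an extension operator.

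Two analytic characterisations are known. Tidten [Ti] gave one by the invariant (DN) of the space of jets, and Frerick [Fr, Theorem 4.6] gave one by inequalities of Markov type for polynomials. On the geometric side, Frerick, Jordá and Wengenroth [FJW] characterised the sets with an operator that loses no derivatives. Goncharov and Ural [GU] solved the problem for a family of Cantor sets, using quantities from potential theory. They also showed that neither densities of Hausdorff contents nor the growth of Markov factors can decide it. To our knowledge the general problem has remained open even for $d=1$.

Roberts and Schmeding [RS] carried the question over to manifolds. They obtained extension operators for sections of vector bundles over closed sets satisfying a *cusp condition*. They deduced that $C^\infty(M,N)\to C^\infty(C,N)$ is a submersion if $C$ is a submanifold with corners or a compact submanifold with rough boundary. Glöckner [Gl2, Theorem 1.13] extended this to all regular closed sets satisfying the cusp condition. Michor [Mi2] constructed manifolds of mappings on regular closed sets that are assumed to have an extension operator. This leaves the following question.

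**Problem.** For exactly which closed sets $C\subseteq M$ does restriction of sections split, and for which is restriction of $N$-valued maps a submersion?

### Statement of results

An *analytic disc* is a map $\varphi$ from the closed unit disc to $\mathbb C^d$ that is holomorphic near that disc. Its *centre* is $\varphi(0)$. We write $\lambda$ for normalised arc length on the unit circle $\mathbb T$.

**Definition 1.1.** A locally closed set $F\subseteq\mathbb R^d\subseteq\mathbb C^d$ satisfies the *disc condition* if, for every compact $L\subseteq F$ and every $\varepsilon>0$, there are $\sigma,t_0\in(0,1)$ with the following property. Whenever $x\in L$ and $0<t<t_0$, each $z\in\mathbb C^d$ with $|z-x|<t$ is the centre of an analytic disc $\varphi$ such that
$$|\varphi-x|<t^\sigma\qquad\text{and}\qquad \lambda\{\zeta\in\mathbb T:\operatorname{dist}(\varphi(\zeta),F)\ge t^2\}<\varepsilon .$$
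A closed subset of a manifold satisfies the disc condition if its images in the charts of some atlas do.

The choice of atlas turns out to be irrelevant. Let $M$ be a finite-dimensional manifold and $C\subseteq M$ *any* closed set. For a vector bundle $E\to M$, let $\mathcal E_c(C,E)$ be the space of compactly supported Whitney jets of sections along $C$.

**Theorem A.** *Let $E\to M$ have finite positive rank. The restriction map $\Gamma_c(M,E)\to\mathcal E_c(C,E)$ has a continuous linear right inverse if and only if $C$ satisfies the disc condition.*

Compact $C\subseteq\mathbb R^d$ and the trivial line bundle give Mityagin's setting. For the nonlinear problem we show that the Whitney jets from $C$ to a manifold $N$ always form a manifold $\mathcal E(C,N)$. As in [RS], $C^\infty_{\rm fS}(M,N)$ is the manifold of smooth maps with the fine very strong topology.

**Theorem B.** *Let $N$ be a manifold of finite positive dimension. For the restriction map $\operatorname{res}\colon C^\infty_{\rm fS}(M,N)\to\mathcal E(C,N)$ the following are equivalent.*

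1. *$C$ satisfies the disc condition.*
2. *$\operatorname{res}$ is a submersion.*
3. *$\operatorname{res}$ is a locally trivial smooth fibre bundle, possibly with empty fibres over some components.*
4. *$\operatorname{res}$ has a $C^1$ section over some non-empty open set.*

**Corollary C.** *If $C\subseteq D\subseteq M$ are closed and $C$ satisfies the disc condition, then $\mathcal E(D,N)\to\mathcal E(C,N)$ is a submersion. No condition on $D$ is needed.*

On the line the discs can be eliminated. For non-empty compact $X\subseteq\mathbb R$ and $t>0$ put
$$I_t(X)=\min_\nu\iint\log\frac1{\max(|y-y'|,t)}\,d\nu(y)\,d\nu(y'),$$
where $\nu$ runs through the probability measures on $X$. Up to a factor $2$, the number $e^{-I_t(X)}$ is the logarithmic capacity of the $t$-neighbourhood of $X$ in $\mathbb C$.

**Theorem D.** *A closed set $F\subseteq\mathbb R$ has an extension operator if and only if, for every compact $L\subseteq F$,*
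$$\lim_{\sigma\to0}\ \liminf_{t\to0}\ \inf_{x\in L}\ \int_t^{t^\sigma}\frac{dr}{r\,I_t(F\cap[x-r,x+r])}=\infty.\tag{W}$$
*For compact subsets of $\mathbb R$, having an extension operator is invariant under bi-Hölder homeomorphisms between the sets.*

In the plane the property is not even bi-Lipschitz invariant (Example 3.3). A criterion there has to involve more than the orders of magnitude of distances.

For the sets treated in [RS], our spaces agree with the ones used there, so Theorems A and B contain the corresponding results of that paper (Remark 7.1). We do not treat the separate recognition problem: when does a function on the interior of $C$, all of whose derivatives extend continuously, define a Whitney jet? Nor do we treat the infinite-dimensional targets and finite orders of differentiability allowed in [Gl2].

Section 2 collects the results we quote, and Section 3 contains the main argument. Sufficiency is reduced to Tidten's criterion through estimates for Taylor polynomials, as is usual in this subject (cf. [Fr]). For necessity we use the Ohsawa–Takegoshi theorem as Demailly does in [De], and Poletsky's theorem supplies the discs. A related link between polynomial inequalities and pluripotential theory is the recent theorem of Białas-Cież and Pierzchała [BP] that Markov sets have Hölder continuous Green functions; we do not use it. Theorems A and D are proved in Sections 4 and 5. Section 6 constructs $\mathcal E(C,N)$, and Section 7 proves Theorem B. The patching argument and the canonical charts follow [RS, Mi1], and the bundle trivialisation adapts an idea of Palais [Pa].

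## 2. Preliminaries and notation

Finite-dimensional manifolds are Hausdorff, $\sigma$-compact, without boundary and of positive dimension. Smoothness in infinite dimensions is meant in Bastiani's sense. A *submersion* is a map that in suitable charts is the projection of a product onto a factor.

We write $B(z,r)$ for open balls in $\mathbb C^d$, and put
$$B_{\mathbb R}(x,r)=B(x,r)\cap\mathbb R^d,\qquad F_\delta=\{z\in\mathbb C^d:\operatorname{dist}(z,F)<\delta\}.$$
For compact $Q\subseteq\mathbb R^d$, $\mathcal D(Q)$ is the Fréchet space of smooth functions supported in $Q$, with the norms $\|f\|_m=\max_{|\alpha|\le m}\sup|\partial^\alpha f|$. Real operators are complexified when needed. A function or section is *flat* on a set if it vanishes there with all derivatives. The letter $c$ denotes constants that may change from line to line.

We use three elementary facts.

* For compact $K\subseteq\mathbb R^d$ and $0<\delta\le1$ there is a smooth function $\chi_{K,\delta}\colon\mathbb R^d\to[0,1]$, equal to $1$ near $K$ and supported in $K_\delta$, with $\|\chi_{K,\delta}\|_m\le c_m\delta^{-m}$.
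* For $f\in C_c^\infty(\mathbb R^d)$ and $q\le m$, the Landau–Kolmogorov inequality reads
$$\|f\|_q\le c_m\|f\|_0^{1-q/m}\|f\|_m^{q/m}.\tag{2.1}$$
* For polynomials $T$ of degree at most $m$ and $x\in\mathbb R^d$, scaling and equivalence of norms give
$$\sup_{B(x,r)}|T|\le c_m\sup_{B_{\mathbb R}(x,r)}|T|.\tag{2.2}$$

By Whitney's theorem, the space $\mathcal E(K)$ of Whitney jets on a compact set $K$ is the quotient of $C^\infty(\mathbb R^d)$ by the functions flat on $K$. We write $j_K$ for the quotient map. An *extension operator* is a continuous linear right inverse of $j_K$. The topology of $\mathcal E(K)$ is given by the seminorms
$$\|\xi\|_m=\inf\{\|f\|_m:f\in C_c^\infty(\mathbb R^d),\ j_Kf=\xi\}.$$
Likewise, $\mathcal E_c(C,E)$ is the quotient of the (LF)-space $\Gamma_c(M,E)$ by the closed subspace of sections flat on $C$, with quotient map $j$.

**Theorem 2.1** (Tidten [Ti]). *Let $K\subseteq\mathbb R^d$ be compact. Suppose that for every $q$ there are $m$ and $c$ with $\|\xi\|_q^2\le c\|\xi\|_0\|\xi\|_m$ for all $\xi\in\mathcal E(K)$. Then $K$ has an extension operator.*

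**Theorem 2.2** (Poletsky [Po]). *Let $v$ be bounded and upper semicontinuous on a domain $\Omega\subseteq\mathbb C^d$. Then $z\mapsto\inf_\varphi\int_{\mathbb T}v\circ\varphi\,d\lambda$, with the infimum over analytic discs in $\Omega$ with centre $z$, is the largest plurisubharmonic minorant of $v$.*

**Theorem 2.3** (Ohsawa–Takegoshi [OT], for a point). *Let $\Omega\subseteq\mathbb C^d$ be a ball of radius at most $1$, let $w$ be bounded and plurisubharmonic on $\Omega$, and let $z\in\Omega$. There is a holomorphic function $h$ on $\Omega$ with $h(z)=e^{w(z)}$ and $\int_\Omega|h|^2e^{-2w}\le c_d$, where $c_d$ depends only on $d$.*

**Theorem 2.4** ($\Omega$-lemma [Mi1, 8.7], [Gl1, Appendix F]). *Let $E_1,E_2$ be vector bundles of finite rank over $M$, and let $O\subseteq E_1$ be an open neighbourhood of the zero section. Let $\Theta\colon O\to E_2$ be smooth and fibre-preserving, and suppose it preserves the zero section. Then $\{s\in\Gamma_c(M,E_1):s(M)\subseteq O\}$ is open, and $s\mapsto\Theta\circ s$ maps it smoothly into $\Gamma_c(M,E_2)$.*

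## 3. The disc condition

Let $F$ be closed in an open set $U\subseteq\mathbb R^d$. For $x\in F$, $r,\delta>0$ and $z\in B(x,r)$ put
$$\omega_{x,r,\delta}(z)=\inf_\varphi\lambda\{\zeta\in\mathbb T:\varphi(\zeta)\notin F_\delta\},$$
where $\varphi$ runs through the analytic discs in $B(x,r)$ with centre $z$. This number lies in $[0,1]$ and does not increase when $r$ or $\delta$ grows. Since $F_\delta$ is open, Theorem 2.2 shows that $\omega_{x,r,\delta}$ is the largest plurisubharmonic function on $B(x,r)$ that is at most $1$ everywhere and at most $0$ on $F_\delta$.

For $A\ge1$, say that $F$ satisfies $(\mathrm D_A)$ if for every compact $L\subseteq F$ and every $\varepsilon>0$ there are $\sigma,t_0\in(0,1)$ such that
$$\omega_{x,t^\sigma,t^A}<\varepsilon\quad\text{on }B(x,t)\qquad(x\in L,\ 0<t<t_0).$$
The disc condition is $(\mathrm D_2)$. Note that $\sigma$ may always be decreased.

**Theorem 3.1.** *The following are equivalent.*

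* (i) *$F$ satisfies the disc condition.*
* (ii) *$F$ satisfies $(\mathrm D_A)$ for every $A\ge1$.*
* (iii) *For every compact $Q\subseteq U$ there are a compact $Q'\subseteq U$ and a continuous linear map $P\colon\mathcal D(Q)\to\mathcal D(Q')$ such that $Pf-f$ is always flat on $F$, and $Pf=0$ whenever $f$ is flat on $F$.*

*Proof.* Clearly (ii) implies (i).

**(iii) implies (ii).** Fix $L$, $A$ and $\varepsilon\in(0,1)$. Let $Q\subseteq U$ be a compact neighbourhood of $L$, take $P$ as in (iii), and put $K=F\cap Q$. By continuity there are integers $m(k)\ge k$ with $\|Pf\|_k\le c_k\|f\|_{m(k)}$. Put $p=m(0)$.

For $f\in\mathcal D(Q)$ and $0<\delta\le1$, the function $f-\chi_{K,\delta}f$ is flat on $F$. Hence $Pf=P(\chi_{K,\delta}f)$. Applying Taylor's formula to $f-Pf$ at a point $x\in L$, we obtain
$$\sup_{B_{\mathbb R}(x,t)}|f|\le c\,\|\chi_{K,\delta}f\|_p+c_k\,t^k\|f\|_{m(k)}.\tag{3.1}$$

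Choose an integer $n$ with $n\varepsilon\ge A(d+p)+1$, and put
$$k=n+1,\qquad\sigma=\frac1{d+m(k)}.$$
Let $t$ be small, and put $r=t^\sigma$ and $\delta=t^A/2$. Suppose that $\omega:=\omega_{x,r,t^A}$ satisfies $\omega(z)\ge\varepsilon$ for some $x\in L$ and $z\in B(x,t)$. The constants below do not depend on $t$, $x$ or $z$.

Apply Theorem 2.3 on $B(x,r)$ with $w=n\log(1/t)\,(\omega-1)$. We have $e^w\le1$ everywhere and $e^w=t^n$ on $F_{t^A}$. So we get a holomorphic $h$ with
$$|h(z)|\ge t^{n(1-\varepsilon)},\qquad\int_{B(x,r)}|h|^2\le c,\qquad\int_{B(x,r)\cap F_{t^A}}|h|^2\le c\,t^{2n}.\tag{3.2}$$
The Cauchy estimates on balls of radius $r/2$ and $\delta$ give
$$|\partial^\alpha h|\le c_\alpha r^{-d-|\alpha|}\ \text{ on }B(x,r/2),\qquad|\partial^\alpha h|\le c_\alpha t^n\delta^{-d-|\alpha|}\ \text{ on }B(x,r/2)\cap F_\delta .$$

Fix a smooth function $\eta$ supported in $B_{\mathbb R}(0,1/2)$ and equal to $1$ on $B_{\mathbb R}(0,1/4)$. Put $f(y)=\eta((y-x)/r)\,h(y)$ for $y\in\mathbb R^d$. For small $t$ we have $f\in\mathcal D(Q)$ and $f=h$ on $B_{\mathbb R}(x,t)$. Leibniz's rule yields
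$$\|f\|_{m(k)}\le c\,r^{-d-m(k)}=c\,t^{-1},\qquad\|\chi_{K,\delta}f\|_p\le c\,t^{n-A(d+p)}.$$
By (3.1), therefore, $|h|\le c\,t^{n-A(d+p)}$ on $B_{\mathbb R}(x,t)$.

On $B(x,t)$, the function $h$ differs from its Taylor polynomial of degree $k-1$ at $x$ by at most $c\,t^kr^{-d-k}\le c\,t^n$. By (2.2), the bound on the real ball thus passes to the complex ball:
$$|h(z)|\le c\,t^{n-A(d+p)}\le c\,t^{n(1-\varepsilon)+1}.$$
For small $t$ this contradicts (3.2), which proves $(\mathrm D_A)$.

**(i) implies (iii).** We first show that a *compact* set $K$ satisfying the disc condition has an extension operator.

*Step 1: from scale $t^2$ to scale $t$.* Fix $\varepsilon\in(0,1)$, take $\sigma,t_0$ from Definition 1.1 with $L=K$, and let $m\ge1$. For $f\in C_c^\infty(\mathbb R^d)$ with $\|f\|_m\le1$ put
$$\mu(t)=\sup\{|f(y)|:y\in K_t\cap\mathbb R^d\}.$$
We claim that, with $c$ independent of $f$ and $t$,
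$$\mu(t)\le c\,\bigl(\mu(t^2)+t^{\sigma m}\bigr)^{1-\varepsilon}\qquad(0<t\le1).\tag{3.3}$$
Since $\mu\le1$, we may assume $t<t_0$. Put $b=\mu(t^2)+t^{\sigma m}\le2$. Let $x\in K$ and $y\in B_{\mathbb R}(x,t)$, and let $T$ be the Taylor polynomial of $f$ of degree $m-1$ at $x$. Then $|T|\le c$ on $B(x,1)$, and $|f-T|\le c\,t^{\sigma m}$ on $B_{\mathbb R}(x,3t^\sigma)$.

Take a disc $\varphi$ with centre $y$ as in Definition 1.1. If $\varphi(\zeta)\in B(x',t^2)$ with $x'\in K$, then $B_{\mathbb R}(x',t^2)\subseteq B_{\mathbb R}(x,3t^\sigma)$. So $|T|\le cb$ on $B_{\mathbb R}(x',t^2)$, and (2.2) gives $|T(\varphi(\zeta))|\le cb$. This holds on a subset of $\mathbb T$ of measure at least $1-\varepsilon$, while $|T\circ\varphi|\le c$ everywhere. As $\log|T\circ\varphi|$ is subharmonic, $|T(y)|\le c\,b^{1-\varepsilon}$. Adding the Taylor remainder proves (3.3).

*Step 2: Tidten's criterion.* Given $q\ge1$, make the following choices in order:

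* $n$ with $2^n\ge8q$;
* $\varepsilon$ with $(1-\varepsilon)^n\ge7/8$;
* $\sigma$ as in Step 1;
* $m\ge2^n/\sigma$.

Let $\|f\|_m\le1$ and $a=\sup_K|f|$. Take $t\in(0,1]$ with $\tau:=t^{2^n}\ge a$.

By (3.3), the numbers $b_i=\mu(t^{2^i})+\tau$ satisfy $b_i\le c\,b_{i+1}^{1-\varepsilon}$ for $0\le i<n$. The mean value theorem gives $b_n\le a+c\tau\le c\tau$. Hence $\mu(t)\le c\,\tau^{7/8}$. Since $q/m\le1/8$ and $t^{-q}\le\tau^{-1/8}$, inequality (2.1) yields
$$\|j_Kf\|_q\le\|\chi_{K,t}f\|_q\le c\,\mu(t)^{1-q/m}\,t^{-q}\le c\,\tau^{49/64-1/8}\le c\,\tau^{1/2}.$$
Taking the infimum over the admissible $\tau$ gives $\|j_Kf\|_q^2\le ca\le c\|j_Kf\|_0$. By homogeneity, $\|j_Kf\|_q^2\le c\|j_Kf\|_0\|f\|_m$ for all $f$. We take the infimum over representatives of a given jet, and Theorem 2.1 provides the extension operator.

*Step 3: localisation.* Let $F$ satisfy (i) and let $Q\subseteq U$ be compact. Choose a compact neighbourhood $Q'\subseteq U$ of $Q$. Cover $\partial Q'$ by the interiors of finitely many closed balls $D_i\subseteq\mathbb R^d$ that are disjoint from $Q$, and put
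$$K=(F\cap Q')\cup\bigcup_iD_i .$$

A closed ball has an extension operator [Se]. It therefore satisfies (iii), and hence the disc condition by the first part of the proof. The rest of $K$ lies in the compact set $L=(F\cap Q')\setminus\bigcup_iD_i^\circ$, which is contained in the interior of $Q'$. For $x\in L$ and small $t$ we have $F_{t^2}\cap B(x,t^\sigma)\subseteq K_{t^2}$. Taking the least of finitely many exponents $\sigma$, we see that $K$ satisfies the disc condition.

Let $W$ be an extension operator for $K$, and let $\psi\in\mathcal D(Q')$ equal $1$ near $Q$. Put $Pf=\psi\,Wj_Kf$. If $f\in\mathcal D(Q)$ is flat on $F$, then it is flat on $K$, so $Pf=0$. For every $f\in\mathcal D(Q)$, the function $Pf-f=\psi\,(Wj_Kf-f)$ is flat on $F$. ∎

**Corollary 3.2.** *If a closed subset of a manifold satisfies the disc condition, then so does its image in every chart.*

*Proof.* Condition (iii) is invariant under diffeomorphisms. Condition (i) is local, because $t^\sigma\to0$ and a compact set is a finite union of arbitrarily small compact sets. ∎

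**Example 3.3.** Suppose that $0\in F\subseteq\mathbb R^2$ and that $|y_2|\le c_k|y|^k$ on $F$ near $0$, for every $k$. This covers exponentially thin cusps and subsets of the first axis. Take $\varepsilon=1/4$, $x=0$ and $z=(0,t/2)$. For small $t$, the second component of a disc as in Definition 1.1 would be bounded by $1$, and by $2t^2$ on three quarters of $\mathbb T$. This would force $t/2\le(2t^2)^{3/4}$, so the disc condition fails.

Now let $X=\{\sum_{i\ge1}a_i9^{-i}:a_i\in\{0,8\}\}$. The set $X\times X$ has an extension operator by the main theorem of [FJW]. Matching the four pairs of digits with $0,2,4,6$ gives a bi-Lipschitz map of $X\times X$ onto
$$\Bigl\{\sum_{i\ge1}b_i9^{-i}:b_i\in\{0,2,4,6\}\Bigr\}\times\{0\}.$$
This subset of the plane has no extension operator.

## 4. Proof of Theorem A

A continuous linear right inverse of $j\colon\Gamma_c(M,E)\to\mathcal E_c(C,E)$ amounts to a continuous linear operator $P$ on $\Gamma_c(M,E)$ with two properties: $Ps-s$ is always flat on $C$, and $P$ annihilates the sections flat on $C$.

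Suppose that $C$ satisfies the disc condition. Choose a locally finite cover of $M$ by relatively compact chart domains $U_i$ over which $E$ is trivial. Choose also a partition of unity $(\chi_i)$ with compact supports $Q_i\subseteq U_i$. By Corollary 3.2, Theorem 3.1(iii) gives operators $P_i$ for the sets $Q_i$. We apply them componentwise and put
$$Ps=\sum_iP_i(\chi_is).$$
On sections supported in a fixed compact set only finitely many terms occur, so $P$ is continuous on the inductive limit $\Gamma_c(M,E)$. The section $Ps-s=\sum_i(P_i(\chi_is)-\chi_is)$ is flat on $C$. If $s$ is flat on $C$, then every term of $Ps$ vanishes.

Conversely, let $P$ be given. Let $U$ be a chart domain carrying a frame $e_1,e_2,\dots$ of $E$, with dual frame $e^1,e^2,\dots$. For compact $Q\subseteq U$ choose $\psi\in C_c^\infty(U)$ equal to $1$ near $Q$. The operator $f\mapsto\psi\,e^1(P(fe_1))$ on $\mathcal D(Q)$ satisfies Theorem 3.1(iii). Hence $C$ satisfies the disc condition. ∎

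The sum defining $P$ is locally finite for arbitrary smooth sections, and the converse only uses sections supported in $Q$. So the same equivalence holds for the Fréchet spaces of sections and jets without support conditions.

## 5. A Wiener test on the line

We start with a version of Frostman's theorem for the truncated kernel.

**Lemma 5.1.** *Let $X\subseteq\mathbb R$ be compact and non-empty, let $\nu$ attain $I=I_t(X)$, and put*
$$V_X(z)=\int\log\max(|z-y|,t)\,d\nu(y).$$
*Then $V_X$ is continuous and subharmonic on $\mathbb C$, and harmonic off $\overline{X_t}$. Moreover, $V_X\le-I+\log2$ on $\overline{X_t}$, and $V_X\ge-I-\log2$ on $\mathbb C$.*

*Proof.* The first assertions are clear. Varying $\nu$ towards a point mass shows that $V_X\le-I$ on $X$. Since $\int V_X\,d\nu=-I$, equality holds on $S=\operatorname{supp}\nu$. Also $|V_X(z)-V_X(z')|\le\log2$ whenever $|z-z'|\le t$. This gives the upper bound on $\overline{X_t}$ and the lower bound on $\overline{S_t}$. Off $\overline{S_t}$ the function is harmonic and tends to $+\infty$ at infinity, so the minimum principle gives the lower bound everywhere. ∎

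*Proof of Theorem D.* By Section 4, it suffices to compare (W) with the disc condition. Denote the integral in (W) by $J(x,t,\sigma)$. For $x\in F$ and $k\ge0$ put
$$\Lambda=\log\frac1t,\qquad r_k=t^{2^{-k}},\qquad X_k=F\cap[x-r_k,x+r_k],$$
$$I_k=I_t(X_k),\qquad w_k=\frac{2^{-k}\Lambda}{I_k}.$$
We use indices $k\le n$, and take $t$ small depending on $n$ but not on $x$. Since $I_k\ge2^{-k}\Lambda-\log2$, we have $0<w_k\le2$. Monotonicity of $I_t$ gives
$$\frac12\sum_{k=0}^{n-1}w_k\le J(x,t,2^{-n})\le\sum_{k=1}^nw_k .$$
Thus (W) says that $\liminf_{t\to0}\inf_{x\in L}\sum_{k=0}^nw_k$ tends to $\infty$ with $n$.

**(W) implies the disc condition.** Let $n\ge3$, let $\rho$ be small, and put
$$t=\rho^3,\qquad\sigma=2^{-n},\qquad u=\omega_{x,\rho^\sigma,\rho^2}.$$
Then $u$ is defined on $\overline{B(x,r_n)}$ and vanishes on $\overline{F_t}$. Let $M_k\in[0,1]$ be its maximum on $\overline{B(x,r_k)}$.

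For $k<n$, the function $g=V_{X_k}+I_k+\log2$ is non-negative by Lemma 5.1. Directly from its definition,
$$g\ge\beta:=I_k-2^{-k-1}\Lambda>0\ \text{ on }\partial B(x,r_{k+1}),\qquad g\le I_k-2^{-k}\Lambda+\log4\ \text{ on }\overline{B(x,r_k)}.$$
The maximum principle on $B(x,r_{k+1})\setminus\overline{(X_k)_t}$ shows that $u\le M_{k+1}\,g/\beta$ on $B(x,r_{k+1})$. Hence
$$M_k\le M_{k+1}\Bigl(1-\frac{2^{-k-1}\Lambda-\log4}{\beta}\Bigr)\le M_{k+1}\Bigl(1-\frac{w_k}4\Bigr).$$
Since $\rho<r_2$, we obtain
$$u\le M_2\le\exp\Bigl(-\frac14\sum_{k=2}^{n-1}w_k\Bigr)\quad\text{on }B(x,\rho).$$
By (W), we can choose $n$ so that this is less than $\varepsilon$ for all $x\in L$ and all small $\rho$.

**The disc condition implies (W).** Suppose that (W) fails for $L$. Then there are $b<\infty$, $t_i\to0$ and $x_i\in L$ with $\sum_{k=0}^iw_k(x_i,t_i)\le b$. After passing to a subsequence, $w_k(x_i,t_i)$ converges for each $k$, and the limits have sum at most $b$. So there is an index $l$ such that, for every fixed $n>l$,
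$$\sum_{k=l}^nw_k(x_i,t_i)\le\frac1{10}\qquad\text{for all large }i.$$
Fix $n$, and let $(x,t)=(x_i,t_i)$ with $i$ large. Put $Y_l=X_l$, and $Y_k=\{y\in X_k:|y-x|\ge r_{k-1}\}$ for $l<k\le n$. Omitting the empty sets, define the subharmonic function
$$u=1+\sum_{k=l}^n\frac{2V_{Y_k}}{I_k}.$$

Each $V_{Y_k}$ is non-positive on $B(x,r_n)$. Since $I_t(Y_k)\ge I_k$, Lemma 5.1 gives $V_{Y_k}\le-I_k/2$ on $(Y_k)_t$. These neighbourhoods cover $F_t\cap B(x,r_n/2)$. Therefore $u\le\omega_{x,r_n/2,t}$ on $B(x,r_n/2)$.

The mean of $\log|z-y|$ over the circle $|z-x|=r_l$ is $\log\max(r_l,|y-x|)$. For $y\in Y_k$ this is at least $-2^{1-k}\Lambda$. So the mean of $u$ over that circle is at least
$$1-4\sum_{k=l}^nw_k\ge\frac35 .$$
Consequently $\omega_{x,r_n/2,t}(z)\ge3/5$ at some point $z$ of the circle.

Put $\rho=r_{l+1}$ and $A=2^{l+1}$. Then $z\in B(x,\rho)$ and $t=\rho^A$. Given any $\sigma\in(0,1)$, choose $n$ with $2^{l+1-n}<\sigma$. For large $i$ we have $\rho^\sigma\le r_n/2$, and so $\omega_{x,\rho^\sigma,\rho^A}(z)\ge3/5$. Thus $(\mathrm D_A)$ fails, and by Theorem 3.1 so does the disc condition.

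**Invariance.** Let $\psi\colon K\to K'$ be a bi-Hölder bijection of compact subsets of $\mathbb R$. For some $a\ge1$ and all sufficiently close $y,y'\in K$,
$$|y-y'|^a\le|\psi(y)-\psi(y')|\le|y-y'|^{1/a}.$$
Pushing measures forward gives, for small $r\ge t$,
$$I_{t^a}\bigl(K'\cap[\psi(x)-r^{1/a},\psi(x)+r^{1/a}]\bigr)\le a\,I_t\bigl(K\cap[x-r,x+r]\bigr).$$
Substituting $r'=r^{1/a}$ yields $J_{K'}(\psi(x),t^a,\sigma/a^2)\ge a^{-2}J_K(x,t,\sigma)$. So (W) passes from $K$ to $K'$, and the converse follows by symmetry. ∎

**Example 5.2.** Consider the symmetric Cantor set whose basic intervals have lengths $\ell_{i+1}=\ell_i^\alpha$, where $\alpha>1$. Put $\beta=\log2/\log\alpha$. For $u\ge\tau$, its portion within distance $e^{-\tau}$ of one of its points has covering number comparable to $(u/\tau)^\beta$ at scale $e^{-u}$. The uniform measure is then optimal up to constants, and $I_t$ of that portion is comparable to $\tau+\int_\tau^\Lambda(\tau/u)^\beta\,du$. Hence
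$$J(x,t,\sigma)\asymp\int_\sigma^1\frac{dv}{v+v^\beta\int_v^1u^{-\beta}\,du}.$$
This diverges as $\sigma\to0$ exactly when $\beta\ge1$. We recover the known result of Goncharov and his collaborators that an extension operator exists if and only if $\alpha\le2$; see [GP, Section 3].

## 6. Manifolds of mappings for closed sets

Let $C\subseteq M$ be any closed set. Consider smooth maps $f\colon U\to N$ defined on open neighbourhoods $U$ of $C$. Call two of them equivalent if their Taylor series agree at every point of $C$. We write $jf$ for the class of $f$, and $\mathcal E(C,N)$ for the set of classes.

The space $\mathcal E_c(C,E)$ is unchanged if $M$ is replaced by an open neighbourhood $U$ of $C$. Indeed, choose $\chi\in C^\infty(M,[0,1])$ equal to $1$ near $C$ and supported in $U$. Multiplication by $\chi$ and extension by zero induce mutually inverse continuous maps.

Fix a local addition on $N$ [Mi1, Section 10]. This is a smooth map $\Sigma\colon TN\to N$ with $\Sigma(0_y)=y$ such that $(\pi,\Sigma)$ is a diffeomorphism of $TN$ onto an open set $\Delta\subseteq N\times N$. For $f\colon U\to N$ as above, define the injective map
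$$\Phi_f\colon\mathcal E_c(C,f^*TN)\to\mathcal E(C,N),\qquad js\mapsto j(\Sigma\circ s).$$

**Proposition 6.1.** *The maps $\Phi_f$ are the inverse charts of a smooth Hausdorff manifold structure on $\mathcal E(C,N)$. For $C=M$ this manifold is $C^\infty_{\rm fS}(M,N)$. In the charts given by $f\in C^\infty(M,N)$, the map $\operatorname{res}$ is the quotient map*
$$j\colon\Gamma_c(M,f^*TN)\to\mathcal E_c(C,f^*TN).$$

*Proof.* The images of the $\Phi_f$ cover $\mathcal E(C,N)$, since $\Phi_f(0)=jf$. Suppose that $\Phi_f(js_0)=\Phi_g(js_1)$. The formula
$$\Theta(x,v)=(\pi,\Sigma)^{-1}\bigl(g(x),\Sigma(v)\bigr)$$
defines a smooth fibre-preserving map from an open set $O\subseteq f^*TN$ to $g^*TN$, and $s_0(C)\subseteq O$. Choose an open set $U'\supseteq C$, contained in the domains of $f$ and $g$, with $s_0(U')\subseteq O$. By Theorem 2.4,
$$H(s)=\Theta\circ(s_0+s)-\Theta\circ s_0$$
is a smooth map from an open zero-neighbourhood in $\Gamma_c(U',f^*TN)$ to $\Gamma_c(U',g^*TN)$. The sections $\Theta\circ s_0$ and $s_1$ have the same jets along $C$, so
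$$\Phi_f(js_0+js)=\Phi_g\bigl(js_1+jH(s)\bigr).$$

Since $j$ is open, the domain of $\Phi_g^{-1}\Phi_f$ is a neighbourhood of $js_0$. Moreover $jH(s)=\bar H(js)$ for a well-defined map $\bar H$. Its iterated directional derivatives exist and are given by
$$d^k\bar H(js;jv_1,\dots,jv_k)=j\,d^kH(s;v_1,\dots,v_k).$$
They are continuous because $j\times\dots\times j$ is open. Thus the changes of charts are smooth.

The resulting topology is Hausdorff, because the finite-order jets at points of $C$ are continuous and separate the points of $\mathcal E(C,N)$. For $C=M$ the charts are the canonical charts of [Mi1]. The last assertion follows from the definitions. ∎

The same computation with two different local additions shows that the structure does not depend on $\Sigma$.

## 7. Proof of Theorem B

**(1) implies (2).** By Proposition 6.1 and Theorem A, in charts $\operatorname{res}$ is a continuous linear map with a continuous linear right inverse. Such a map is isomorphic to the projection of a product onto a factor. In particular, the fibres of $\operatorname{res}$ are split submanifolds.

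**Each of (2) and (3) implies (4).** Both provide smooth local sections near any point of the image, and the image contains the jets of constant maps.

**(4) implies (1).** Let $f$ be a value of a $C^1$ local section. The derivative of that section at $jf$ is a continuous linear right inverse of $\Gamma_c(M,f^*TN)\to\mathcal E_c(C,f^*TN)$. Theorem A applies, since $\dim N\ge1$.

**(1) implies (3).** We first construct diffeomorphisms that move a prescribed point of $N$. Choose a Riemannian metric on $N$ and a smooth function $\beta\colon\mathbb R\to[0,1]$ with $\beta(0)=1$ and $\beta=0$ on $[1,\infty)$. There is $c_0>0$ such that, for $v\in T_yN$ with $|v|<c_0$, the map
$$w\mapsto w+\beta(|w|^2)\,v$$
is a diffeomorphism of $T_yN$. Transport it to $N$ by $\Sigma|_{T_yN}$ and extend it by the identity. This gives diffeomorphisms $\psi_v$ of $N$ with
$$\psi_{0_y}=\operatorname{id},\qquad\psi_v(y)=\Sigma(v).$$
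The map $(v,y')\mapsto\psi_v(y')$ is smooth. Indeed, it is smooth where $(\pi v,y')\in\Delta$, and it equals $y'$ unless $(\pi v,y')$ lies in the image of the unit disc bundle, which is a closed subset of $N\times N$ contained in $\Delta$. By the inverse function theorem, $(v,y')\mapsto\psi_v^{-1}(y')$ is smooth too.

Now fix $jf\in\mathcal E(C,N)$, with $f\colon U\to N$. Theorem A for $C\subseteq U$ provides a continuous linear right inverse
$$W\colon\mathcal E_c(C,f^*TN)\to\Gamma_c(U,f^*TN).$$
For $\xi$ in the image of $\Phi_f$ put $s_\xi=W\Phi_f^{-1}(\xi)$. Then $\mathcal V=\{\xi:\sup|s_\xi|<c_0\}$ is an open neighbourhood of $jf$.

Embed $f^*TN$ isometrically in a trivial bundle $U\times\mathbb R^n$, with orthogonal projections $\Pi_x$. Extended by zero, $s_\xi$ is an element of $C_c^\infty(M,\mathbb R^n)$ that depends smoothly on $\xi$. With $\chi$ as in Section 6, define smooth maps on $M\times\{|v|<c_0\}\times N$ by
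$$\Psi^\pm(x,v,y)=\begin{cases}\psi^{\pm1}_{\chi(x)\Pi_xv}(y)&\text{if }x\in U,\\ y&\text{if }x\notin U.\end{cases}$$
For $\xi\in\mathcal V$ and $g\in C^\infty(M,N)$ put
$$T^\pm_\xi(g)(x)=\Psi^\pm\bigl(x,s_\xi(x),g(x)\bigr).$$
The maps $T_\xi^+$ and $T_\xi^-$ are mutually inverse, and both are smooth in $(\xi,g)$. To see the smoothness near $(\xi_0,g_0)$, put $g_1=T^\pm_{\xi_0}(g_0)$ and apply Theorem 2.4 to
$$(x,v,w)\mapsto(\pi,\Sigma)^{-1}\Bigl(g_1(x),\ \Psi^\pm\bigl(x,s_{\xi_0}(x)+v,\Sigma(w)\bigr)\Bigr).$$
This map is defined near the zero section of $(M\times\mathbb R^n)\oplus g_0^*TN$, takes values in $g_1^*TN$, and preserves the zero section.

Near $C$ we have $\Psi^+(x,s_\xi(x),f(x))=\Sigma(s_\xi(x))$, and this map has jet $\xi$. By the chain rule for $\Psi^+$ and $\Psi^-$, we have $jg=jf$ if and only if $jT^+_\xi(g)=\xi$. Hence
$$\mathcal V\times\operatorname{res}^{-1}(jf)\to\operatorname{res}^{-1}(\mathcal V),\qquad(\xi,g)\mapsto T_\xi^+(g),$$
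is a diffeomorphism over $\mathcal V$. Its inverse is $g\mapsto(jg,\,T^-_{jg}(g))$. ∎

*Proof of Corollary C.* Let $f$ be defined on an open neighbourhood $U$ of $D$. In the associated charts the restriction is the continuous linear map $\mathcal E_c(D,f^*TN)\to\mathcal E_c(C,f^*TN)$. Composing the operator $W$ above with restriction to $D$ gives a continuous linear right inverse. ∎

**Remark 7.1.** In [RS], a function on a regular closed set is called smooth if it is smooth in the interior and all its derivatives extend continuously. If the set has no narrow fjords, which is one half of the cusp condition, these functions are exactly the Whitney jets [Bi, Proposition 2.16]. The section spaces of [RS] are then our spaces $\mathcal E_c(C,E)$, and the canonical charts used there are the $\Phi_f^{-1}$.

The cusp condition yields an extension operator [RS, Theorem A], so it implies the disc condition. Our results therefore contain Theorems A and B and Corollary C of [RS], as well as [Gl2, Theorem 1.13(a)]. They also apply to sets without interior, such as the Cantor sets of Example 5.2 with $\alpha\le2$.

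For an arbitrary regular closed set, an extension operator in the sense of [RS] forces every smooth section to be a Whitney jet. So such an operator exists if and only if this recognition property and the disc condition both hold.
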